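\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\swapnumbers
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exs}[Thm]{Examples}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}

\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\newcommand{\vnx}{\mathbin{\bar\rtimes}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Tempered representations of hyperbolic groups]
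{Tempered representations of hyperbolic groups split into a regular and an injective part}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that every tempered representation of a hyperbolic group which is disjoint from the regular one generates an injective von Neumann algebra. The enveloping von Neumann algebra of the reduced $C^*$-algebra of a non-amenable hyperbolic group $\Gamma$ is determined: it is isomorphic to $L(\Gamma)\oplus\Oo_2^{**}$. In particular, the non-nuclear algebra $C^*_r(\mathbb F_2)$ has exactly one non-injective factor representation, up to quasi-equivalence. The result is established for all weakly amenable bi-exact groups and for their reduced crossed products, and a version relative to a family of subgroups is given. The same method applies to generalized circular operators and shows that the $C^*$-algebras they generate are mutually non-isomorphic.
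\end{abstract}
\maketitle

\section{Introduction}

The tuples of operators which obey all the norm inequalities satisfied by a given bounded tuple $X$ are just the representations of the $C^*$-algebra generated by $X$. Ernest \cite{e} reduced the problem of their unitary equivalence to the case of tuples generating factors. Niemiec \cite{n} completed this reduction with a prime decomposition, valid for arbitrary tuples of closed densely defined operators. He also showed that every \textit{ideal} (a unitarily invariant class closed under direct sums and reduced parts) splits each tuple into a part in the ideal and a part completely outside it. These theories take the primes as given. They do not tell us which factors really occur for a given $X$, or for a given separable $C^*$-algebra $A$. The classical information on this question is the following.
\begin{enumerate}[(GM1)]
\item If $A$ is not of type I, it has factor representations of types II and III (Glimm \cite{gl}).
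\item In that case \textit{every} properly infinite injective von Neumann algebra with separable predual is generated by a representation of $A$ (Mar\'echal \cite{ma}, together with \cite{co,ew}).
\item All factor representations of $A$ are injective iff $A$ is nuclear (Connes \cite{co}, Choi and Effros \cite{ce}).
\end{enumerate}
For nuclear algebras the list of infinite factors is thus known. For a non-nuclear one, (GM3) supplies a single non-injective factor. By analogy with (GM1) and (GM2) one could expect that it is always accompanied by many others, of various types.

The aim of this paper is to show that the opposite happens for the most classical non-nuclear algebras, and to find the complete list for them. Let $\Gamma$ be a non-amenable hyperbolic group, for instance the free group $\mathbb F_2$. We prove that
\begin{quote}
\textit{a tempered representation of $\Gamma$ with no nonzero square-summable matrix coefficient generates an injective von Neumann algebra,}
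\end{quote}
and that
\begin{equation}\label{eq:main}
C^*_r(\Gamma)^{**}\cong L(\Gamma)\oplus\Oo_2^{**},
\end{equation}
where $\Oo_2$ is the Cuntz algebra. So all properly infinite representations of $C^*_r(\Gamma)$ are injective, and the regular representation alone is responsible for the failure of nuclearity. When $\Gamma$ has infinite conjugacy classes, the completely non-injective part of a tempered representation is classified up to unitary equivalence by one number. As far as we know, these statements are new already for $\mathbb F_2$, and no non-nuclear $C^*$-algebra with only countably many non-injective factor representations was known before.

The phenomenon is confined neither to group algebras nor to algebras with a trace. For every action of $\Gamma$ on a unital nuclear $C^*$-algebra $B$, the bidual of $B\rtimes_r\Gamma$ is the direct sum of the von Neumann crossed product $B^{**}\vnx\Gamma$ and an injective algebra. For each $\mu\in(0,1)$ we also exhibit a single operator whose $C^*$-algebra has only one non-injective factor representation, and this one is of type III$_\mu$. Hence, in contrast with (GM1), nuclearity is detected neither by the representations of type III nor by the semifinite ones.

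Our hypotheses come from the structure theory of II$_1$ factors. Ozawa \cite{oz1} deduced solidity of $L(\Gamma)$ from local reflexivity and the Akemann--Ostrand property \cite{ao}. Weak amenability was brought into the subject by Ozawa and Popa \cite{op}, and was combined with bi-exactness by Chifan and Sinclair \cite{cs} and by Popa and Vaes \cite{pv}. All these works study subalgebras of the algebra generated by the regular representation, whereas we study the remaining representations. The link between the two is provided by self-polar forms. The facts on them gathered in Section~2 are essentially due to Pusz and Woronowicz \cite{pw}, Pisier \cite{pi1} and Haagerup (see \cite[Chapter~23]{pi2} and the appendix of \cite{bmo}); we include their proofs. The new step is made in Section~3. There the self-polar form of an arbitrary state is dominated by a limit of coefficients of the regular bimodule, and this limit is then cut down by a central projection of the bidual.

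The principal results are Theorems~\ref{thm:test}, \ref{thm:cusp}, \ref{thm:model} and \ref{thm:tuples}.
\vspace{0.3cm}

\textbf{Notation and terminology.} Inner products are linear in the first variable. Representations of unital algebras are unital, and groups are countable. Representations and states of a $C^*$-algebra $A$ are identified with their normal extensions to $A^{**}$. A representation $\pi$ is \textit{injective} if the von Neumann algebra $\pi(A)''$ is injective. A positive functional $\varphi$ is \textit{supported} by a projection $w\in A^{**}$ if $\varphi(1-w)=0$. We write $\bar A$ for the complex conjugate algebra, $\odot$ for the algebraic tensor product and $\otimes$ for the minimal one; $\|\cdot\|_{\min}$ is the norm of the latter. A unitary representation of $\Gamma$ is \textit{tempered} if it is weakly contained in the left regular representation $\lambda$, that is, if it extends to $C^*_r(\Gamma)$. As usual, $L(\Gamma)=\lambda(\Gamma)''$. Our general reference is \cite{bo}.

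\section{Background on self-polar forms}

Let $\N$ be a von Neumann algebra in standard form on $L^2(\N)$, with conjugation $J$ (see \cite{h1}). For $\varphi\in\N_*^+$ let $\xi_\varphi$ be the vector of the natural cone which represents $\varphi$. The \textit{self-polar form} of $\varphi$ is the sesquilinear form
$$
s_\varphi(x,y)=\scalar{xJyJ\xi_\varphi}{\xi_\varphi}=\scalar{x\xi_\varphi}{Jy^*\xi_\varphi}\qquad(x,y\in\N).
$$
We abbreviate $s_\varphi(x,x)$ to $s_\varphi[x]$. Let $p$ be the support of $\varphi$. The algebra $p\N p$ is in standard form on the range of $pJpJ$, where $\xi_\varphi$ is cyclic and separating. Let $\Delta$ be the corresponding modular operator. We shall use the following properties.
\begin{enumerate}[(SP1)]
\item $s_\varphi(x,y)=s_\varphi(pxp,pyp)$, and $s_\varphi(x,y)=\scalar{x\xi_\varphi}{\Delta^{1/2}y\xi_\varphi}$ for $x,y\in p\N p$. In particular, $s_\varphi$ is positive semidefinite.
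\item $s_\varphi(x,1)=\varphi(x)$ and $|s_\varphi(x,y)|^2\leq\varphi(x^*x)\varphi(yy^*)$.
\item The function $x\mapsto s_\varphi[x]$ is weak$^*$ lower semicontinuous.
\end{enumerate}
The first two follow directly from the definition. The third holds because $s_\varphi[x]=\sup_y\bigl(2\operatorname{Re}s_\varphi(x,y)-s_\varphi[y]\bigr)$.

We begin with the maximality property from \cite{pw}.

\begin{Lem}\label{lem:max}
Let $t$ be a Hermitian form on $\N$ such that
$$
|t(x,y)|^2\leq\varphi(x^*x)\varphi(yy^*)\qquad(x,y\in\N).
$$
Then $t(x,x)\leq s_\varphi[x]$ for each $x\in\N$.
\end{Lem}
\begin{proof}
Since $t$ is Hermitian, $t(x,\cdot)$ and $t(\cdot,x)$ vanish whenever $xp=0$ or $px=0$. So $t(x,y)=t(pxp,pyp)$, and by (SP1) we may assume that $p=1$. Put $\xi=\xi_\varphi$. As $\|\Delta^{1/2}y\xi\|^2=\varphi(yy^*)$, there is a contraction $T$ with $t(x,y)=\scalar{Tx\xi}{\Delta^{1/2}y\xi}$. The space $\N\xi$ is a core for $\Delta^{1/2}$, and so the symmetry of $t$ gives
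\begin{equation}\label{eq:sym}
\scalar{T\eta}{\Delta^{1/2}\zeta}=\scalar{\Delta^{1/2}\eta}{T\zeta}
\end{equation}
for all $\eta,\zeta$ in the domain of $\Delta^{1/2}$.

Let $E_n$ be the spectral projection of $\Delta$ for $[1/n,n]$. On its range consider $S=\Delta^{1/4}E_nTE_n\Delta^{-1/4}$. This operator is selfadjoint by \eqref{eq:sym}, and it is similar to a contraction. Hence $\|S\|\leq1$. For $\eta=E_nx\xi$ we obtain
$$
\scalar{T\eta}{\Delta^{1/2}\eta}=\scalar{S\Delta^{1/4}\eta}{\Delta^{1/4}\eta}\leq\scalar{\eta}{\Delta^{1/2}\eta}.
$$
It remains to let $n\to\infty$.
\end{proof}

The next lemma expresses, for one state at a time, an observation of Pisier and Haagerup: a map need not be positive in order to control self-polar forms.

\begin{Lem}\label{lem:cb}
Let $\theta\colon\M\to\N$ be a normal map between von Neumann algebras with $\|\theta\|_{cb}\leq C$. For every normal state $\varphi$ of $\N$ there is $\psi\in\M_*^+$ such that $\|\psi\|\leq2C^2$ and
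$$
s_\varphi[\theta(x)]\leq s_\psi[x]\qquad(x\in\M).
$$
\end{Lem}
\begin{proof}
By the factorization theorem for completely bounded maps \cite[Appendix~B]{bo}, we have $\theta(x)=V^*\sigma(x)W$ on $L^2(\N)$, where $\sigma$ is a representation of $\M$ and $\|V\|,\|W\|\leq C^{1/2}$. Since $\theta$ is normal, the singular part of $\sigma$ contributes nothing, and we may take $\sigma$ normal. Put
$$
\psi(x)=C\scalar{\sigma(x)W\xi_\varphi}{W\xi_\varphi}+C\scalar{\sigma(x)V\xi_\varphi}{V\xi_\varphi}.
$$
Then $\|\psi\|\leq2C^2$, $\|\theta(x)\xi_\varphi\|^2\leq\psi(x^*x)$ and $\|\theta(y)^*\xi_\varphi\|^2\leq\psi(yy^*)$. By (SP2), Lemma~\ref{lem:max} applies to $\psi$ and the form $t(x,y)=s_\varphi(\theta(x),\theta(y))$.
\end{proof}

Finally, we need their criterion for injectivity.

\begin{Pro}\label{pro:inj}
Suppose there is a constant $K$ such that
\begin{equation}\label{eq:OH}
\sum_{j=1}^n s_\varphi[x_j]\leq K\Bigl\|\sum_{j=1}^n x_j\otimes\bar x_j\Bigr\|_{\min}
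\end{equation}
for each normal state $\varphi$ of $\N$ and all finite systems $x_1,\ldots,x_n\in\N$. Then $\N$ is injective.
\end{Pro}
\begin{proof}
Let $\Pi$ be the representation of $\N\odot\bar\N$ given by $\Pi(x\otimes\bar y)=xJyJ$. Fix a normal state $\varphi$ and put $\omega(u)=\scalar{\Pi(u)\xi_\varphi}{\xi_\varphi}$. We shall show that $\omega$ extends to a state of $\N\otimes\bar\N$.

Let $\mathcal U$ be the convex cone of all selfadjoint tensors of the form $\sum_jx_j\otimes\bar x_j$. It contains $1$ and all powers of its members. So for $u\in\mathcal U$ and $k\geq1$, Jensen's inequality and \eqref{eq:OH} give
$$
\omega(u)^{2k}\leq\omega(u^{2k})\leq K\|u\|_{\min}^{2k}.
$$
Thus $\omega(u)\leq\|u\|_{\min}$. Applying this to $u+\|u\|_{\min}1$, we see that $\omega(u)$ does not exceed the maximum of the spectrum of $u$.

Consequently, the functions $f\mapsto f(u)-\omega(u)$ ($u\in\mathcal U$) on the state space of $\N\otimes\bar\N$ form a convex cone which contains no strictly negative function. By the Hahn--Banach theorem they all have nonnegative integrals with respect to one probability measure. Its barycenter $f$ is a state with $f\geq\omega$ on $\mathcal U$.

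The flip $\kappa(x\otimes\bar y)=y\otimes\bar x$ extends to a conjugate-linear $*$-automorphism of $\N\otimes\bar\N$ which fixes $\mathcal U$ pointwise. Replacing $f$ by the mean of $f$ and $\overline{f\circ\kappa}$, we may assume that the form $t(x,y)=f(x\otimes\bar y)$ is Hermitian. The real part of $x\otimes\bar x$ belongs to $\mathcal U$, and therefore $t(x,x)\geq s_\varphi[x]$. So $t-s_\varphi$ is positive semidefinite. It vanishes at $(1,1)$, whence $t(x,1)=s_\varphi(x,1)=\varphi(x)$. Now the Schwarz inequality for $f$ yields
$$
|t(x,y)|^2\leq f(x^*x\otimes1)\,f(1\otimes\overline{yy^*})=\varphi(x^*x)\varphi(yy^*).
$$
By Lemma~\ref{lem:max}, $t=s_\varphi$. This means that $f$ extends $\omega$.

It follows that $\Pi$ is contractive for $\|\cdot\|_{\min}$ on the cyclic subspace of $\xi_\varphi$, which is the range of the central support of $\varphi$. These central supports have supremum $1$, so $\Pi$ extends to $\N\otimes\bar\N$. We finish as in \cite{el}. By Arveson's theorem, $\Pi$ has a unital completely positive extension $\Psi$ to $\B(L^2(\N))\otimes\bar\N$. Since $1\otimes\bar\N$ lies in the multiplicative domain of $\Psi$, each $\Psi(x\otimes1)$ commutes with $J\N J$. Hence $x\mapsto\Psi(x\otimes1)$ is a conditional expectation onto $\N$.
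\end{proof}

\section{Injective summands of the bidual}

In this section $A$ is a unital $C^*$-subalgebra of a von Neumann algebra $\M$, and $\Cc$ is the $C^*$-algebra generated by $A$ and $JAJ$ on $L^2(\M)$. A positive functional $f$ on $\Cc$ is called \textit{min-continuous} if $a\otimes\bar b\mapsto f(aJbJ)$ extends to a bounded functional on $A\otimes\bar A$. The extension is then positive and has norm $f(1)$.

For a central projection $w\in A^{**}$ we consider two conditions.
\begin{enumerate}[(H1)]
\item There are a constant $C$ and a net of normal maps $\theta_i\colon\M\to A^{**}$ such that $\|\theta_i\|_{cb}\leq C$ and, for each $a\in A$, $\theta_i(a)\to a$ in the weak$^*$ topology of $A^{**}$.
\item Every state of $\Cc$ whose restriction to $A$ is supported by $w$ is min-continuous.
\end{enumerate}

We recall Kirchberg's theorem that an exact $C^*$-algebra $A$ is \textit{locally reflexive} \cite[Chapter~9]{bo}: for every finite-dimensional operator system $E\subset A^{**}$ there is a net of completely positive contractions $E\to A$ which converges to the inclusion in the point-weak$^*$ topology.

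\begin{Thm}\label{thm:test}
If $A$ is exact and \textup{(H1)} and \textup{(H2)} hold, then $wA^{**}$ is injective.
\end{Thm}
\begin{proof}
Fix a state $\varphi$ of $A$ supported by $w$, and let $s_\varphi$ be its self-polar form on $A^{**}$. Note that $s_\varphi[x]=s_\varphi[wx]$, and that on $wA^{**}$ this is the self-polar form computed in $wA^{**}$.

Apply Lemma~\ref{lem:cb} to $\theta_i$. We get vectors $\xi_i\in L^2(\M)$ such that $\|\xi_i\|^2\leq2C^2$ and
$$
s_\varphi[\theta_i(a)]\leq\scalar{aJaJ\xi_i}{\xi_i}\qquad(a\in A).
$$
After passing to a subnet, the vector functionals of $\xi_i$ converge on $\Cc$ to a positive functional $f$ of norm at most $2C^2$. By (H1) and (SP3),
\begin{equation}\label{eq:dom}
s_\varphi[a]\leq f(aJaJ)\qquad(a\in A).
\end{equation}

The functional $f$ need not be min-continuous. We claim, however, that \eqref{eq:dom} survives when $f$ is cut down by $w$. Let $\eta$ be the cyclic vector of the GNS representation of $f$, and let $L(a)$ and $R(a)$ be the images of $a$ and $JaJ$ in it. Both $L$ and the conjugate-linear representation $R$ extend normally to $A^{**}$, and their ranges commute. The projection $L(w)R(w)$ commutes with the image of $\Cc$. Put $\eta'=L(w)R(w)\eta$ and let $f'$ be the vector functional of $\eta'$ on $\Cc$.

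By Kaplansky's density theorem there is a net of selfadjoint contractions $e_k\in A$ which converges $\sigma$-strongly to $w$. Substituting $e_ka$ for $a$ in \eqref{eq:dom} and using (SP3), we obtain
\begin{align*}
s_\varphi[a]=s_\varphi[wa]&\leq\liminf_k s_\varphi[e_ka]\\
&\leq\lim_k\scalar{L(e_k)R(e_k)L(a)R(a)\eta}{\eta}=f'(aJaJ),
\end{align*}
as claimed. Since $L(w)\eta'=\eta'$, the restriction of $f'$ to $A$ is supported by $w$. So $f'$ is min-continuous by (H2). As $f'(1)\leq2C^2$, we conclude that
\begin{equation}\label{eq:onA}
\sum_{j=1}^n s_\varphi[a_j]\leq2C^2\Bigl\|\sum_{j=1}^n a_j\otimes\bar a_j\Bigr\|_{\min}\qquad(a_1,\ldots,a_n\in A).
\end{equation}

Now let $x_1,\ldots,x_n\in wA^{**}$, and let $E\subset A^{**}$ be the operator system which they generate. Take completely positive contractions $\beta_l\colon E\to A$ as in the definition of local reflexivity. Then (SP3) and \eqref{eq:onA} give
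\begin{align*}
\sum_js_\varphi[x_j]&\leq2C^2\liminf_l\Bigl\|\sum_j\beta_l(x_j)\otimes\overline{\beta_l(x_j)}\Bigr\|_{\min}\\
&\leq2C^2\Bigl\|\sum_jx_j\otimes\bar x_j\Bigr\|_{\min}.
\end{align*}
The constant does not depend on $\varphi$, so Proposition~\ref{pro:inj} applies to $wA^{**}$.
\end{proof}

\section{Cuspidal representations of crossed products}

A group $\Gamma$ is \textit{weakly amenable} \cite{ch} if there are finitely supported functions $m_i\colon\Gamma\to\mathbb C$, converging pointwise to $1$, such that the Schur multipliers $[m_i(gh^{-1})]_{g,h}$ of $\B(\ell^2\Gamma)$ are uniformly (completely) bounded.

Let $\G$ be a nonempty family of subgroups of $\Gamma$. Denote by $c_0(\Gamma;\G)$ the closed ideal of $\ell^\infty(\Gamma)$ generated by the characteristic functions $1_{s\Lambda t}$, where $s,t\in\Gamma$ and $\Lambda\in\G$. The group $\Gamma$ is \textit{bi-exact relative to $\G$} if it is exact and the left-right action of $\Gamma\times\Gamma$ on the spectrum of $\ell^\infty(\Gamma)/c_0(\Gamma;\G)$ is amenable (see \cite[Sections~15.1--15.2]{bo}). When $\G$ consists of the trivial subgroup only, $\Gamma$ is called \textit{bi-exact}.

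\begin{Exs}\label{exs:groups}
\begin{enumerate}[(A)]
\item Hyperbolic groups are bi-exact \cite[Section~5.3]{bo} and weakly amenable \cite{oz2}.
\item The same holds for discrete subgroups of connected simple Lie groups of real rank one with finite center (see \cite{oz1,ch}).
\item A product $\Gamma_1\times\cdots\times\Gamma_n$ of such groups is weakly amenable. It is bi-exact relative to the $n$ subgroups obtained by omitting one factor \cite[Section~15.3]{bo}.
\end{enumerate}
\end{Exs}

Let $\alpha$ be an action of $\Gamma$ on a unital $C^*$-algebra $B$. Put $A=B\rtimes_r\Gamma$ and let $u_g\in A$ be the canonical unitaries.

\begin{Def}
A representation $\pi$ of $A$ is \textit{induced from a subgroup $\Lambda$} if there is a projection $p$ commuting with $\pi(B)$ and with all $\pi(u_h)$, $h\in\Lambda$, such that the projections $\pi(u_s)p\pi(u_s)^*$, $s\Lambda\in\Gamma/\Lambda$, are mutually orthogonal and sum to $1$. A representation is \textit{$\G$-cuspidal} if it is disjoint from every representation of $A$ induced from a member of $\G$.
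\end{Def}

To verify (H1) we need a crossed product form of a standard consequence of exactness (compare \cite[Section~9.2]{bo}).

\begin{Lem}\label{lem:j}
If $\Gamma$ is exact, the inclusion $B^{**}\subset A^{**}$ and the unitaries $u_g$ define a $*$-homomorphism $j\colon B^{**}\rtimes_r\Gamma\to A^{**}$.
\end{Lem}
\begin{proof}
Let $I$ be the directed set of $\sigma$-strong$^*$ neighborhoods of zero in $B^{**}$. Let $B_I\subset\ell^\infty(I,B)$ be the $C^*$-algebra of all bounded nets which converge $\sigma$-strongly$^*$ in $B^{**}$. Taking the limit is an equivariant $*$-homomorphism $B_I\to B^{**}$, and it is onto by Kaplansky's theorem. Denote its kernel by $B_0$.

Evaluations at the points of $I$ give $*$-homomorphisms $B_I\rtimes_r\Gamma\to A$. On the algebraic crossed product they converge $\sigma$-strongly$^*$ in $A^{**}$. Their limit is therefore contractive, and it extends to a $*$-homomorphism $B_I\rtimes_r\Gamma\to A^{**}$ which vanishes on $B_0\rtimes_r\Gamma$. Since $\Gamma$ is exact, the quotient by this ideal is $B^{**}\rtimes_r\Gamma$.
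\end{proof}

\begin{Thm}\label{thm:cusp}
Let $\Gamma$ be weakly amenable and bi-exact relative to $\G$, and let it act on a unital exact $C^*$-algebra $B$. If $\pi$ is a $\G$-cuspidal representation of $B\rtimes_r\Gamma$ and $\pi(B)''$ is injective, then $\pi(B\rtimes_r\Gamma)''$ is injective.
\end{Thm}
\begin{proof}
The algebra $A=B\rtimes_r\Gamma$ is exact, because $B$ and $\Gamma$ are \cite[Section~10.2]{bo}. Let $z$ be the largest central projection of $B^{**}$ for which $zB^{**}$ is injective. It is $\Gamma$-invariant, and hence central in $A^{**}$. Let $w\leq z$ be the largest central projection of $A^{**}$ annihilated by all representations induced from members of $\G$. Then $\pi(w)=1$. So it is enough to check (H1) and (H2) for $w$ and the inclusion
$$
A\subset\M:=B^{**}\vnx\Gamma.
$$

We start with (H1). Take $m_i$ as in the definition of weak amenability. The corresponding Schur multipliers of $B^{**}\bar\otimes\B(\ell^2\Gamma)$ restrict to uniformly completely bounded maps
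$$
\M\ni x\mapsto\sum_gm_i(g)x_gu_g\in B^{**}\rtimes_r\Gamma,
$$
where $x_g\in B^{**}$ are the Fourier coefficients of $x$. Compose them with the map $j$ of Lemma~\ref{lem:j} to get $\theta_i\colon\M\to A^{**}$. Each $\theta_i$ is normal, since the sum is finite and $x\mapsto x_g$ is normal. We have $\theta_i(a)\to a$ in norm for $a$ in the algebraic crossed product of $B$, and thus for all $a\in A$.

We pass to (H2). Let $J_0$ be the conjugation of $L^2(B^{**})$, and let $U_g$ be the canonical unitary implementation of the action on this space. Then $L^2(\M)=L^2(B^{**})\otimes\ell^2\Gamma$, and for $b\in B$ and $g,h\in\Gamma$,
\begin{align*}
b(\zeta\otimes\delta_h)&=b\zeta\otimes\delta_h,&JbJ(\zeta\otimes\delta_h)&=J_0\alpha_h(b)J_0\zeta\otimes\delta_h,\\
u_g(\zeta\otimes\delta_h)&=U_g\zeta\otimes\delta_{gh},&Ju_gJ(\zeta\otimes\delta_h)&=\zeta\otimes\delta_{hg^{-1}}.
\end{align*}
Thus $\ell^\infty(\Gamma)$, acting on the second factor, commutes with $B$ and $JBJ$. The unitaries $u_g$ and $Ju_gJ$ implement its left and right translations.

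Let $f$ be a state of $\Cc$ whose restriction to $A$ is supported by $w$. Extend it to a state of the $C^*$-algebra $\widetilde\Cc$ generated by $\Cc$ and $\ell^\infty(\Gamma)$. Let $\sigma$ be the GNS representation of the extension, $\eta$ its cyclic vector, and $L$ the restriction of $\sigma$ to $A$. Then $L(w)\eta=\eta$. We claim that
\begin{equation}\label{eq:kill}
\sigma(c_0(\Gamma;\G))=\{0\}.
\end{equation}

Fix $\Lambda\in\G$ and $t\in\Gamma$. The sets $s\Lambda t$, $s\Lambda\in\Gamma/\Lambda$, are disjoint and are permuted by left translations. So the projection
$$
Q=\sum_{s\Lambda\in\Gamma/\Lambda}\sigma(1_{s\Lambda t})
$$
commutes with $L(A)$, and the part of $L$ on its range is induced from $\Lambda$. Hence $Q\eta=QL(w)\eta=0$. It follows that $\sigma(c_0(\Gamma;\G))$ annihilates $\eta$. The ideal $c_0(\Gamma;\G)$ is invariant under two-sided translations and commutes with $B$ and $JBJ$. Therefore the space of vectors annihilated by it is invariant under $\sigma(\widetilde\Cc)$. As $\eta$ is cyclic, \eqref{eq:kill} follows.

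Further, the projection $L(z)$ lies in $L(B)''$ and is central in $L(A)''$, so it commutes with $\sigma(\widetilde\Cc)$. It fixes $\eta$ and hence equals $1$. Thus $L(B)''$ is injective, and consequently semidiscrete \cite[Section~9.3]{bo}. This means that the product of $L|_B$ with any commuting representation is continuous for the minimal norm.

Put $D=\ell^\infty(\Gamma)/c_0(\Gamma;\G)$. By the last paragraph and \eqref{eq:kill}, $\sigma$ gives a representation of $B\otimes\bar B\otimes D$. It is covariant for the natural action of $\Gamma\times\Gamma$, implemented by $\sigma(u_gJu_hJ)$. This action is amenable on the central subalgebra $D$, so the full and the reduced crossed products coincide \cite[Section~4.3]{bo}. We obtain a representation of
$$
(B\otimes\bar B\otimes D)\rtimes_r(\Gamma\times\Gamma)\supset(B\otimes\bar B)\rtimes_r(\Gamma\times\Gamma)=A\otimes\bar A
$$
which sends $a\otimes\bar b$ to $\sigma(aJbJ)$ for $a,b\in A$. So $f$ is min-continuous, and Theorem~\ref{thm:test} completes the proof.
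\end{proof}

\begin{Cor}\label{cor:cross}
Let a weakly amenable bi-exact group $\Gamma$ act on a unital nuclear $C^*$-algebra $B$. Then
$$
(B\rtimes_r\Gamma)^{**}\cong(B^{**}\vnx\Gamma)\oplus\N,
$$
where the first summand corresponds to the regular representation and $\N$ is injective. In particular, every tempered representation of $\Gamma$ disjoint from $\lambda$ is injective.
\end{Cor}
\begin{proof}
A representation induced from the trivial subgroup is the regular covariant representation built from the representation of $B$ on the range of $p$. So it extends normally to $B^{**}\vnx\Gamma$. Let $\N$ be the kernel of the normal surjection $(B\rtimes_r\Gamma)^{**}\to B^{**}\vnx\Gamma$. A faithful normal representation of $\N$ is then cuspidal for the family consisting of the trivial subgroup. Since $B^{**}$ is injective, Theorem~\ref{thm:cusp} applies to it. For the last claim take $B=\mathbb C$.
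\end{proof}

Every nonzero subrepresentation of $\lambda$ has a nonzero square-summable coefficient. So Corollary~\ref{cor:cross} contains the first assertion announced in the Introduction.

\section{Model for the enveloping von Neumann algebra}

We now identify the injective summand of $C^*_r(\Gamma)^{**}$. Write $\M\preccurlyeq\N$ if the von Neumann algebra $\M$ is isomorphic to a direct summand of $\N$. The Cantor--Bernstein argument, applied to central projections, shows that $\M\preccurlyeq\N\preccurlyeq\M$ implies $\M\cong\N$.

Let us call a nonzero von Neumann algebra \textit{admissible} if it is injective, properly infinite and has separable predual. There are at most $2^{\aleph_0}$ of them up to isomorphism. Let $\U$ be the direct sum of $2^{\aleph_0}$ copies of each. Denote by $F$ the CAR algebra. We shall use two classical theorems.
\begin{enumerate}[(CT1)]
\item Every admissible algebra is generated by a representation of $F$. Indeed, it is approximately finite-dimensional \cite{co,h2}, and so it is generated by an increasing sequence of factors of types I$_{2^n}$ \cite{ew}.
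\item If $A$ is separable and not of type I, there are a $C^*$-subalgebra $A_0\subset A$ and a closed projection $q\in A^{**}$ commuting with $A_0$ such that $qAq=qA_0\cong F$ (\cite{gl}; see \cite[Section~6.7]{pe}).
\end{enumerate}

The following is a form of (GM2) which keeps track of multiplicities.

\begin{Pro}\label{pro:U}
Let $A$ be a separable unital $C^*$-algebra which is not of type I, and let $w\in A^{**}$ be a central projection. Suppose that $wA^{**}$ is injective and properly infinite, and that $(1-w)A^{**}$ has separable predual. Then $wA^{**}\cong\U$.
\end{Pro}
\begin{proof}
Take a maximal family of states supported by $w$ with mutually orthogonal central supports. It has at most $2^{\aleph_0}$ members, and their GNS spaces are separable. So $wA^{**}$ is a direct sum of at most $2^{\aleph_0}$ admissible algebras, that is, $wA^{**}\preccurlyeq\U$.

For the converse write $\U=\bigoplus_{k\in S}\Pp_k$, where each $\Pp_k$ is admissible and $S$ has cardinality $2^{\aleph_0}$. By (CT1) there are representations $\pi_k$ of $F$ generating $\Pp_k$. Choose mutually inequivalent irreducible representations $\rho_k$ ($k\in S$) of $F$. The representations $\pi_k\otimes\rho_k$ of $F\otimes F\cong F$ are mutually disjoint and generate $\Pp_k\bar\otimes\B(\ell^2)\cong\Pp_k$. Hence $\U\preccurlyeq F^{**}$.

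Take $q$ as in (CT2). Then $qA^{**}q\cong F^{**}$. Indeed, $qAq$ is weak$^*$ dense in $qA^{**}q$, so it suffices to show that each state $\omega$ of $qAq$ extends to a normal state. Since $q$ is closed, $1-q$ is the supremum of an increasing net of positive elements of $A$. The state $a\mapsto\omega(qaq)$ of $A$ vanishes on this net. So it is supported by $q$, and it gives the required extension.

Consequently, there are mutually orthogonal central projections $e_k\in A^{**}$ such that $e_k$ is the central support of $e_kq$ and $e_kqA^{**}q\cong\Pp_k$. The algebra $e_kA^{**}$ is generated by the GNS representation of a state with support $e_kq$, so it has separable predual. In this algebra the projection $e_kq$ is properly infinite and has full central support. It is therefore equivalent to $e_k$, and $e_kA^{**}\cong\Pp_k$.

Finally, $(1-w)e_k\neq0$ for at most countably many $k$. Omitting these indices does not change the isomorphism class of $\U$. Thus $\U\preccurlyeq wA^{**}$.
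\end{proof}

\begin{Thm}\label{thm:model}
Let $\Gamma$ be a non-amenable, weakly amenable, bi-exact group (for example, a non-amenable hyperbolic group).
\begin{enumerate}[\upshape(I)]
\item $C^*_r(\Gamma)^{**}\cong L(\Gamma)\oplus\Oo_2^{**}$.
\item A von Neumann algebra with separable predual is generated by a tempered representation of $\Gamma$ iff it is isomorphic to $eL(\Gamma)\oplus\Pp$, where $e$ is a central projection of $L(\Gamma)$ and $\Pp$ is zero or admissible.
\item If $\Gamma$ has infinite conjugacy classes, then $\lambda$ is the only non-injective tempered factor representation of $\Gamma$, up to quasi-equivalence.
\end{enumerate}
\end{Thm}
\begin{proof}
By Corollary~\ref{cor:cross}, $C^*_r(\Gamma)^{**}\cong L(\Gamma)\oplus\N$ with $\N$ injective. Suppose $\N$ is not properly infinite. Then it has a normal tracial state $\tau$. Since $\N$ is semidiscrete, $s_\tau$ defines a state of $\N\otimes\bar\N$, and $s_\tau[u]=1$ for every unitary $u\in\N$. Together with Fell's absorption principle this gives
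$$
|E|\leq\Bigl\|\sum_{g\in E}\lambda(g)\otimes\overline{\lambda(g)}\Bigr\|_{\min}=\Bigl\|\sum_{g\in E}\lambda(g)\Bigr\|
$$
for each finite set $E\subset\Gamma$. By Kesten's criterion $\Gamma$ is amenable, a contradiction.

The algebra $C^*_r(\Gamma)$ is not nuclear, so it is not of type I, and Proposition~\ref{pro:U} yields $\N\cong\U$. The algebra $\Oo_2$ is nuclear and not of type I, and its unit is properly infinite. So the same proposition, with $w=1$, yields $\Oo_2^{**}\cong\U$. This proves (I).

The algebras generated by tempered representations are precisely the direct summands of $L(\Gamma)\oplus\U$, which gives (II). In (III), $L(\Gamma)$ is a non-injective factor, and every factor representation not quasi-equivalent to $\lambda$ generates a summand of $\N$.
\end{proof}

Since $L(\Gamma)$ is the finite part of the algebra in (I), we get

\begin{Cor}\label{cor:iso}
For two groups $\Gamma_1$ and $\Gamma_2$ as in Theorem~\textup{\ref{thm:model}},
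$$
C^*_r(\Gamma_1)^{**}\cong C^*_r(\Gamma_2)^{**}\iff L(\Gamma_1)\cong L(\Gamma_2).
$$
\end{Cor}

\section{Decompositions of tuples of operators}

Let $X$ and $T$ be $N$-tuples of bounded operators. We say that $T$ is \textit{dominated} by $X$ if $\|p(T,T^*)\|\leq\|p(X,X^*)\|$ for every polynomial $p$ in $2N$ non-commuting variables. Equivalently, $T$ is the image of $X$ under a representation of the unital $C^*$-algebra $C^*(X)$. The tuples generating injective von Neumann algebras form an ideal in the sense of \cite{n}. So $T$ has an injective part and a completely non-injective part. We shall identify the latter for two kinds of $X$.

Let $\ell_1,\ell_2$ and $r_1,r_2$ be the left and the right creation operators on the full Fock space over $\mathbb C^2$. For $0<\mu\leq1$ the \textit{generalized circular operator} is
$$
c_\mu=\ell_1+\sqrt\mu\,\ell_2^*.
$$
Let $\M_\mu$ be the von Neumann algebra which it generates. The following facts are known.
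\begin{enumerate}[(GC1)]
\item $\M_\mu$ is a non-injective factor, of type III$_\mu$ for $\mu<1$ and of type II$_1$ for $\mu=1$. The vacuum vector is cyclic and separating, and its modular conjugation satisfies $Jc_\mu J=r_2+\sqrt\mu\,r_1^*$ (Shlyakhtenko \cite{sh}).
\item There are finitely supported functions $m_i$ on $\{0,1,2,\ldots\}$, converging pointwise to $1$, such that multiplying the Wick words of length $n$ by $m_i(n)$ defines normal maps of $\M_\mu$ with uniformly bounded cb-norms (Houdayer and Ricard \cite[Section~3]{hr}).
\end{enumerate}

\begin{Thm}\label{thm:tuples}
Let $X$ be either
\begin{enumerate}[\upshape(a)]
\item the tuple $(\lambda(g_1),\ldots,\lambda(g_N))$, where $g_1,\ldots,g_N$ generate a non-amenable hyperbolic group with infinite conjugacy classes, or
\item the single operator $c_\mu$, where $0<\mu\leq1$.
\end{enumerate}
Then every $T$ dominated by $X$ has a unique decomposition $T=T'\oplus T''$ such that $T'$ is unitarily equivalent to a reduced part of a multiple of $X$ and $T''$ generates an injective von Neumann algebra.
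\end{Thm}
\begin{proof}
Put $A=C^*(X)$ and $\M=A''$. Let $wA^{**}$ be the kernel of the normal surjection $A^{**}\to\M$, and let $\pi$ be the representation with $\pi(X)=T$. It suffices to show that $wA^{**}$ is injective. Indeed, the projections $\pi(1-w)$ and $\pi(w)$ then give a decomposition of the required kind. In any such decomposition $\pi(w)$ vanishes on the space of $T'$, and $\pi(1-w)$ vanishes on the space of $T''$ because $\M$ is a non-injective factor. So the decomposition is unique.

In case (a) we apply Corollary~\ref{cor:cross}. In case (b) we verify the assumptions of Theorem~\ref{thm:test}. The algebra $A$ is exact, as a subalgebra of the nuclear Toeplitz--Cuntz algebra $C^*(\ell_1,\ell_2)$. The Wick words of bounded length span a finite-dimensional space of polynomials in $c_\mu$ and $c_\mu^*$, and every such polynomial lies in one of these spaces. So the maps of (GC2) have finite rank, take values in $A$, and converge on $A$ pointwise in norm to the identity. This is (H1).

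Let $f$ be a state as in (H2). Extend it to a state of $\B(L^2(\M))$, and write the extension as $f_1+f_2$, where $f_1$ is normal, $f_2$ vanishes on the compact operators, and both are positive. The restriction of $f_1$ to $A$ extends normally to $\M$, so it is supported by $1-w$. It is also majorized by $f|_A$, so it is supported by $w$. Hence $f_1=0$, and $f$ factors through the Calkin algebra.

The commutators $[\ell_j,r_k]$ vanish, and the commutators $[\ell_j^*,r_k]$ have rank at most one. So the images of $C^*(\ell_1,\ell_2)$ and $C^*(r_1,r_2)$ in the Calkin algebra commute. By nuclearity, their product is continuous for the minimal norm. These two algebras contain $A$ and, by (GC1), $JAJ$. Thus $f$ is min-continuous.
\end{proof}

The part $T'$ is a normal representation of a factor with separable predual. It is therefore determined up to unitary equivalence by its multiplicity, which is a nonnegative real number or an infinite cardinal. In the language of \cite{n}, every fractal or semiprime dominated by $X$ is either covered by $X$ or generates an injective factor.

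For $\mu<1$ the defining representation of $C^*(c_\mu)$ does not come from a trace. Theorem~\ref{thm:tuples} shows that the $C^*$-algebra remembers it nevertheless.

\begin{Cor}\label{cor:circ}
For $0<\mu\leq1$, the identity representation is the only non-injective factor representation of $C^*(c_\mu)$, up to quasi-equivalence. Consequently:
\begin{enumerate}[\upshape(A)]
\item every automorphism of $C^*(c_\mu)$ extends to an automorphism of $\M_\mu$;
\item for different values of $\mu$ the algebras $C^*(c_\mu)$ are not isomorphic, and not even stably isomorphic;
\item for $\mu<1$ the algebra $C^*(c_\mu)$ is not nuclear, but all its semifinite representations are injective.
\end{enumerate}
\end{Cor}
\begin{proof}
We have shown that $C^*(c_\mu)^{**}$ is the direct sum of $\M_\mu$ and an injective algebra. This gives the first claim and (C). An automorphism of the bidual has to preserve the summand $\M_\mu$, which gives (A). For (B), let $\K$ be the algebra of compact operators on $\ell^2$. The only non-injective factor generated by a representation of $C^*(c_\mu)\otimes\K$ is $\M_\mu\bar\otimes\B(\ell^2)$, and its type determines $\mu$.
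\end{proof}

\section{Concluding remarks}

\textbf{A.} Neither assumption on the group in Corollary~\ref{cor:cross} can be omitted. Suppose $\Lambda$ is an infinite amenable normal subgroup of a non-amenable group $\Gamma$. The representation of $\Gamma$ on $\ell^2(\Gamma/\Lambda)$ is tempered. It is disjoint from $\lambda$, because $\Lambda$ acts trivially. It generates the non-injective algebra $L(\Gamma/\Lambda)$. This applies to $\mathbb Z\times\mathbb F_2$, which is weakly amenable, and to $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$, which is bi-exact \cite{oz3}.
\vspace{0.3cm}

\textbf{B.} Condition (H2) is also necessary for the injectivity of $wA^{**}$, since injective algebras are semidiscrete. So for an exact algebra satisfying (H1), Theorem~\ref{thm:test} characterizes the injective summands of $A^{**}$ in terms of the single bimodule $L^2(\M)$.
\vspace{0.3cm}

\textbf{C.} By \eqref{eq:main}, the tempered representations disjoint from $\lambda$, together with all their intertwiners, form a category which is the same for all non-amenable hyperbolic groups. An isomorphism of the free group factors has recently been announced in \cite{oa}. It is not used above. Combined with Corollary~\ref{cor:iso}, it implies that the whole algebra $C^*_r(\mathbb F_N)^{**}$ is independent of $N\geq2$.
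\vspace{0.3cm}

\textbf{D.} The splitting of $C^*_r(\Gamma)^{**}$ is canonical, but the identification of its injective summand with $\Oo_2^{**}$ uses the axiom of choice. We do not claim that it respects direct integrals or Borel structures. For the Borel comparison of spectra of $C^*$-algebras, see Lupini \cite{lu}.

\begin{thebibliography}{99}

\bibitem{ao} C.A. Akemann and P.A. Ostrand, \textit{On a tensor product $C^*$-algebra associated with the free group on two generators}, J. Math. Soc. Japan \textbf{27} (1975), 589--599.

\bibitem{bmo} J. Bannon, A. Marrakchi, N. Ozawa, \textit{Full factors and co-amenable inclusions}, Comm. Math. Phys. \textbf{378} (2020), 1107--1121.

\bibitem{bo} N.P. Brown and N. Ozawa, \textit{$C^*$-Algebras and Finite-Dimensional Approximations}, Graduate Studies in Mathematics 88, Amer. Math. Soc., Providence, 2008.

\bibitem{cs} I. Chifan and T. Sinclair, \textit{On the structural theory of II$_1$ factors of negatively curved groups}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013), 1--33.

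\bibitem{ce} M.-D. Choi and E.G. Effros, \textit{Separable nuclear $C^*$-algebras and injectivity}, Duke Math. J. \textbf{43} (1976), 309--322.

\bibitem{co} A. Connes, \textit{Classification of injective factors}, Ann. Math. \textbf{104} (1976), 73--115.

\bibitem{ch} M. Cowling and U. Haagerup, \textit{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989), 507--549.

\bibitem{el} E.G. Effros and E.C. Lance, \textit{Tensor products of operator algebras}, Adv. in Math. \textbf{25} (1977), 1--34.

\bibitem{ew} G.A. Elliott and E.J. Woods, \textit{The equivalence of various definitions for a properly infinite von Neumann algebra to be approximately finite dimensional}, Proc. Amer. Math. Soc. \textbf{60} (1976), 175--178.

\bibitem{e} J. Ernest, \textit{Charting the operator terrain}, Mem. Amer. Math. Soc. \textbf{171} (1976).

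\bibitem{gl} J. Glimm, \textit{Type I $C^*$-algebras}, Ann. Math. \textbf{73} (1961), 572--612.

\bibitem{h1} U. Haagerup, \textit{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{h2} U. Haagerup, \textit{A new proof of the equivalence of injectivity and hyperfiniteness for factors on a separable Hilbert space}, J. Funct. Anal. \textbf{62} (1985), 160--201.

\bibitem{hr} C. Houdayer and \'E. Ricard, \textit{Approximation properties and absence of Cartan subalgebra for free Araki--Woods factors}, Adv. in Math. \textbf{228} (2011), 764--802.

\bibitem{lu} M. Lupini, \textit{Solution to Dixmier's Problem about spectra of $C^*$-algebras}, preprint (2026), arXiv:2609.26319.

\bibitem{ma} O. Mar\'echal, \textit{Une remarque sur un th\'eor\`eme de Glimm}, Bull. Sci. Math. (2) \textbf{99} (1975), 41--44.

\bibitem{n} P. Niemiec, \textit{Unitary equivalence and decompositions of finite systems of closed densely defined operators in Hilbert spaces}, Diss. Math. \textbf{482} (2012), 1--106.

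\bibitem{oa} OpenAI, \textit{An isomorphism of the free group factors}, preprint (2026), github.com/openai/math.

\bibitem{oz1} N. Ozawa, \textit{Solid von Neumann algebras}, Acta Math. \textbf{192} (2004), 111--117.

\bibitem{oz2} N. Ozawa, \textit{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008), 271--280.

\bibitem{oz3} N. Ozawa, \textit{An example of a solid von Neumann algebra}, Hokkaido Math. J. \textbf{38} (2009), 557--561.

\bibitem{op} N. Ozawa and S. Popa, \textit{On a class of II$_1$ factors with at most one Cartan subalgebra}, Ann. Math. \textbf{172} (2010), 713--749.

\bibitem{pe} G.K. Pedersen, \textit{$C^*$-Algebras and their Automorphism Groups}, Academic Press, London, 1979.

\bibitem{pi1} G. Pisier, \textit{The operator Hilbert space OH, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. \textbf{122} (1996), no.~585.

\bibitem{pi2} G. Pisier, \textit{Tensor Products of $C^*$-Algebras and Operator Spaces: The Connes--Kirchberg Problem}, Cambridge University Press, 2020.

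\bibitem{pv} S. Popa and S. Vaes, \textit{Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. \textbf{694} (2014), 215--239.

\bibitem{pw} W. Pusz and S.L. Woronowicz, \textit{Functional calculus for sesquilinear forms and the purification map}, Rep. Math. Phys. \textbf{8} (1975), 159--170.

\bibitem{sh} D. Shlyakhtenko, \textit{Free quasi-free states}, Pacific J. Math. \textbf{177} (1997), 329--368.

\end{thebibliography}

\end{document}
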